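\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title{Wild automorphisms of Weyl skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $D_n$ be the skew field of fractions of the complex Weyl algebra
with generators $x_1,\ldots,x_n,\partial_1,\ldots,\partial_n$. Its
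evident automorphisms are the inner ones, the linear symplectic
substitutions, the birational changes of the variables $x_i$, the
gauge transformations by closed rational $1$-forms, and the
automorphisms of $D_{n-1}$ acting on part of the generators. The tame
generators problem asks whether these generate $\Aut(D_n)$. It is the
birational form of the corresponding problem for the Weyl algebra, for
which see \cite{Dix68} and \cite[sect.~4]{BK05}, and a positive answer
would be an analogue of the Noether--Castelnuovo theorem. The same
question arises for the group of birational symplectomorphisms of
$\CC^{2n}$.

We show that both questions have a negative answer for every $n\geq
2$, so in particular already for $D_2$ and $D_3$. In fact, both groups
map onto an infinite direct sum of copies of $\ZZ/2$, in such a way
that all the automorphisms listed above lie in the kernel
(theorems~\ref{thm:poisson} and \ref{thm:skew}). The answer remains
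negative if we add to the list all automorphisms which fix $x_1$, any
set of automorphisms of bounded degree, and all conjugates of these.
The wild automorphisms are explicit. The case $n=1$ is not treated.

The closest published results that we know concern other groups.
Blanc \cite{Bla13} found generators for the group of plane Cremona
transformations which preserve $d\log x\wedge d\log y$. Loginov and
Zhang \cite{LZ24} used the invariants of Lin and Shinder \cite{LS24}
to prove non-generation results for maps which preserve the toric
volume form in higher dimension. Blanc, Lamy and Zimmermann
\cite{BLZ21} mapped the Cremona groups of rank at least three onto
sums of copies of $\ZZ/2$ by counting Sarkisov links. Our
homomorphisms are modelled on theirs, but we count walls in the sense
of \cite{HP98}, and an elementary height inequality replaces the
minimal model program. The inequality rests on the fact that
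differentiation along a Hamiltonian vector field lowers the order of
vanishing of a function only by a controlled amount. Valuations
compatible with a Poisson bracket were studied systematically in
\cite{HTWZ} and \cite{GZ26}. The passage to $D_n$ adapts the reduction
modulo $p$ of Tsuchimoto \cite{Tsu05} and of Belov-Kanel and
Kontsevich \cite{BK05}; skew fields of fractions were reduced modulo
$p$ by Premet \cite{Pre10}.

\section{Setup}

Throughout, $n\geq 2$ and $r:=n+1$. Homomorphisms of $\CC$-algebras
are $\CC$-linear, and valuations on function fields are trivial on
$\CC$. Recall that a Poisson bracket on a field of characteristic zero
extends uniquely to any algebraic extension.

\subsection{Weyl fields}

Let $K=\CC(x_1,\ldots,x_n,y_1,\ldots,y_n)$, with the bracket
$\{y_i,x_j\}=\delta_{ij}$, $\{x_i,x_j\}=\{y_i,y_j\}=0$, and let $G$ be
its group of Poisson automorphisms. A \emph{coordinate} is an element
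$x=g(x_1)$ with $g\in G$. If $K_x$ denotes the Poisson centralizer of
$x$, then $K=K_x(y)$ for $y=g(y_1)$. For $f\in K$, let $\deg_x f$ be
the degree of $f$ as a rational function of $y$ over $K_x$. This does
not depend on the choice of $y$. We put
$$
|g| := \deg_{x_1} g(x_1).
$$

The \emph{tame} subgroup of $G$ is generated by the elements with
$|g|=0$, that is, with $\{x_1,g(x_1)\}=0$. The \emph{tame} subgroup of
$\Aut(D_n)$ is generated by the inner automorphisms and by all $g$
such that $g(x_1)$ commutes with $x_1$. The remaining automorphisms
are \emph{wild}.

\begin{rem}
  An automorphism which fixes $x_1$ or preserves $\CC(x_1,\ldots,x_n)$
  is tame. So is every linear symplectic substitution, since the
  symplectic group is generated by the stabilizer of the span of the
  $x_i$ and by the Fourier transform in the second pair of variables.
  Thus all automorphisms listed in the first paragraph of the
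  introduction are tame.
\end{rem}

\subsection{A cyclic cover}
\label{sec:cover}

Consider the dual lattices
$$
M=\{(m_0,\ldots,m_n)\in\ZZ^{r} \mid \textstyle\sum m_i=0\},\qquad
N=\Bigl(\bigoplus_{i=0}^n\ZZ e_i\Bigr)\big/\,\ZZ(e_0+\cdots+e_n).
$$
Write $t^m=t_0^{m_0}\cdots t_n^{m_n}$ for $m\in M$. Let $R$ be the
symmetric algebra of $N\otimes\CC$, let $\mu_a\in R$ be the linear
element given by $a\in N\otimes \CC$, and let $E$ be the field of
fractions of $R$. The field of fractions $L$ of the Laurent polynomial
ring $E[M]$ is the function field of the cotangent bundle of a torus.
Its bracket is
$$
\{\mu_a,t^m\}=\pair{m}{a}\,t^m,\qquad \{\mu_a,\mu_b\}=\{t^m,t^{m'}\}=0.
$$

The cyclic permutation of the indices is a Poisson automorphism
$\sigma$ of $L$ of order $r$. After diagonalizing its action on the
span of the $t_i$, we have $\CC(t^M)=\CC(z_1,\ldots,z_n)$ with $\sigma
z_i=\zeta^iz_i$ for a primitive $r$-th root of unity $\zeta$. Hence
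$\CC(t^M)^\sigma$ is generated by $f_1=z_1^r$ and $f_i=z_i/z_1^i$,
$2\leq i\leq n$. Let $\eta_i\in L$ be the symbol of the invariant
vector field $\partial/\partial f_i$. Then $x_i\mapsto f_i$,
$y_i\mapsto\eta_i$ is a Poisson isomorphism $K\cong L^\sigma$; compare
\cite{Sch20}. Until section~\ref{sec:modp} we identify $K$ with
$L^\sigma$.

\begin{rem}
  \label{rem:E}
  The field $E$ is algebraically closed in $L$, and it is the
  centralizer of the $\mu_a$. It contains no coordinate. Indeed, if
  $x\in E$, then $\{x,\cdot\}$ is $E$-linear and multiplies each $t^m$
  by an element of $E$ which is zero for $m=0$. If we expand $y\in L$
  in an iterated Laurent series over $E$, the constant term of
  $\{x,y\}$ therefore vanishes. In particular $\{x,y\}\neq-1$.
\end{rem}

For an irreducible $f\in R$, put $N_f=\{b\in N\mid \mu_b\in\CC+\CC
f\}$. This group has rank at most one. For $b\in N_f$ the $E$-linear
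substitution
\begin{equation}
  \label{eq:shear}
  t^m\mapsto f^{\pair{m}{b}}\,t^m
\end{equation}
preserves the bracket, because $\{f,t^m\}$ is a fixed multiple of
$\pair{m}{b}t^m$ when $b\neq0$. We define a valuation of $L$ by
$$
v_{f,b}\Bigl(\sum c_mt^m\Bigr)=\min_m\,\bigl(\ord_f c_m+\pair{m}{b}\bigr),
\qquad c_m\in E.
$$

We call $u\in N$ \emph{regular} if it is primitive and the vectors
$u_i:=\sigma^iu$, $0\leq i\leq n$, span $N\otimes\QQ$. The only linear
relation among them is then $\sum u_i=0$. In particular, no two of
them are proportional. For regular $u$ we set
\begin{equation}
  \label{eq:tau}
  \begin{aligned}
    \tau_u(\mu_a)&=\mu_a, &
    \tau_u(t^m)&=t^m\prod_i\mu_{u_i}^{\pair{m}{u_i}},\\
    \iota_u(\mu_a)&=-\mu_a, &\qquad
    \iota_u(t^m)&=t^{-m}\prod_i\mu_{u_i}^{\pair{m}{u_i}}.
  \end{aligned}
\end{equation}
The map $\tau_u$ is a product of substitutions \eqref{eq:shear}; maps
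of this kind are familiar from the gluing construction of Coulomb
branches \cite{Tel21}. The map $\iota_u$ is the composite of $\tau_u$
with the inversion $(\mu_a,t^m)\mapsto(-\mu_a,t^{-m})$, and it is an
involution. Both commute with $\sigma$, so they define elements of
$G$.

\subsection{Linear systems}

A \emph{reduced system} is a finite-dimensional $\CC$-vector space
$0\neq V\subset E[M]^\sigma$ whose elements have no common irreducible
factor in the factorial ring $E[M]$. The span $VV'$ of the products of
elements of two reduced systems is again a reduced system. For a
valuation $v$ we write $v(V)=\min_{f\in V}v(f)$, so that
$v(VV')=v(V)+v(V')$.

The \emph{exponents} of $V$ are the $m\in M$ which occur in its
elements. They form a finite $\sigma$-invariant set, whose convex hull
therefore contains $0$. The \emph{width}
$$
d(V):=\max m_i-\min m_i \qquad\text{($m$ an exponent of $V$)}
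$$
does not depend on $i$, and $d(VV')=d(V)+d(V')$. With
$\|m\|=\max_i|m_i|$, every exponent has $\|m\|\leq d(V)$, and some
exponent has $\|m\|\geq d(V)/2$. For regular $u$ and $k\in\ZZ$, put
$$
\lambda_{u,k}(V):=v_{\mu_u,(k+1)u}(V)-v_{\mu_u,ku}(V).
$$

Let $x$ be a coordinate, and write $x=A/B$ with coprime $A,B\in E[M]$.
Since $\sigma x=x$, the elements $A$ and $B$ are $\sigma$-invariant up
to units. Their norms $\Nm(A)=\prod\sigma^iA$ and $\Nm(B)$ thus span a
reduced system
$$
V_x=\Nm(B)\cdot(\CC+\CC x^r).
$$
It is unique up to a factor in $E^*$, because $\Nm(t^m)=1$. The
integers $d(x):=d(V_x)$ and $\lambda_{u,k}(x):=\lambda_{u,k}(V_x)$ are
hence well defined. Remark~\ref{rem:E} gives $x^r\notin E$, so
$d(x)\geq1$.

\begin{lem}
  \label{lem:signs}
  Let $x$ be a coordinate.
  \begin{enumerate}
  \item For each regular $u$, the number $\lambda_{u,k}(x)$ is
    positive for $k\ll0$ and negative for $k\gg0$.
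  \item For all but finitely many regular $u$, it is positive for all
    $k<0$ and negative for all $k\geq0$.
  \item For fixed $u$, the functions $\lambda_{u,k}$ on the set of
    coordinates are pairwise distinct.
  \end{enumerate}
\end{lem}

\begin{proof}
  The system $V_x$ has a nonzero exponent, and so $\pair{m}{u}$ takes
  both signs on its exponents. Now $\lambda_{u,k}(x)$ equals
  $\max\pair{m}{u}$ for $k\ll0$ and $\min\pair{m}{u}$ for $k\gg0$. If
  all nonzero coefficients of $\Nm(A)$ and $\Nm(B)$ have order zero
  along $\mu_u$, these equalities hold for $k<0$ and $k\geq0$,
  respectively. This proves (1) and (2). Finally,
  $\lambda_{u,k}\circ\tau_u=\lambda_{u,k+1}$. If two of the functions
  agreed, the sequence $k\mapsto\lambda_{u,k}(x)$ would be periodic,
  contrary to (1).
\end{proof}

\section{Valuations and heights}

The aim of this section is to show that a reduced system with
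$\lambda_{u,0}(V)=0$ has large height, provided that $u$ is long. We
begin with the local estimates.

\begin{notation}
  Let $v$ be a valuation of $L$ whose restriction to $K$ is the order
  of vanishing along a prime divisor $Y$ on a smooth model of $K$, and
  let $\pi$ be the Poisson bivector. We call $v$ \emph{symplectic} if
  $\pi$ is regular and non-degenerate at the generic point of $Y$, and
  \emph{logarithmic} if $\pi$ is a regular section of
  $\bigwedge^2T(-\log Y)$ there. In either case $v$ is
  \emph{admissible}, and we put
  $$
  e(v):=-\min_{a\in N\otimes\CC}v(\mu_a)\in\tfrac1r\ZZ .
  $$
\end{notation}

\begin{rem}
  \label{rem:inertia}
  Let $I\subset\langle\sigma\rangle$ be the inertia group of $v$, and
  $s$ its order. Since the ramification is tame, $v(L^*)=\frac1s\ZZ$,
  and there is a faithful character $\psi$ of $I$ such that $\rho(f)/f$
  has residue $\psi(\rho)^{s\,v(f)}$ for all $\rho\in I$ and $f\in
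  L^*$. In particular, an eigenvector with character $\psi^l$ has
  valuation in $\frac ls+\ZZ$.
\end{rem}

\begin{lem}
  \label{lem:pfaff}
  If $v$ is logarithmic, then $v(\{f,g\})\geq v(f)+v(g)$ for all
  $f,g\in L$. If $v$ is admissible and $g_1,\ldots,g_{2j}\in L$, then
  \begin{equation}
    \label{eq:pfaff}
    v\bigl(\Pf(\{g_i,g_l\})_{i,l}\bigr)\geq v(g_1)+\cdots+v(g_{2j})-1 .
  \end{equation}
  In particular, for linearly independent $a_1,\ldots,a_j\in
  N\otimes\CC$ and any $c_i\in\CC$,
  \begin{equation}
    \label{eq:sum}
    v(\mu_{a_1}-c_1)+\cdots+v(\mu_{a_j}-c_j)\leq1 .
  \end{equation}
\end{lem}

\begin{proof}
  Choose \'etale coordinates $w_1,\ldots,w_{2n}\in K$ at the generic
  point of $Y=\{w_1=0\}$. The valued field $L$ embeds in
  $\kappa((w_1^{1/r}))$ for a finite extension $\kappa$ of
  $\CC(w_2,\ldots,w_{2n})$. Hence the derivations
  $w_1\partial/\partial w_1,\partial/\partial
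  w_2,\ldots,\partial/\partial w_{2n}$ do not decrease $v$ on $L$.
  Express polyvectors in terms of these derivations. If $v$ is
  logarithmic, the coefficients of $\pi$ are regular along $Y$. In
  either case, those of the regular polyvector $\pi^{\wedge j}$ have
  at most a simple pole. This gives the first two assertions.

  For \eqref{eq:sum}, apply \eqref{eq:pfaff} to the $\mu_{a_i}-c_i$
  and to monomials $t^{m^{(1)}},\ldots,t^{m^{(j)}}$ with
  $\det\pair{m^{(l)}}{a_i}\neq0$. The Pfaffian is a nonzero constant
  times the product of these monomials.
\end{proof}

\begin{lem}
  \label{lem:pole}
  Let $u$ be regular and $\Delta=\prod_i\mu_{u_i}$. If $v$ is
  admissible and $e=e(v)>0$, then $v(\Delta)\leq-e$.
\end{lem}

\begin{proof}
  The $u_i$ span $N\otimes\CC$ and have sum zero, so at least two
  factors of $\Delta$ have valuation $-e$. We are done unless some
  factor has positive valuation, which we now assume. Then $v$ is not
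  logarithmic, as lemma~\ref{lem:pfaff} applied to
  $\{\mu_{u_i},t^m\}$ shows. The factors of positive valuation are
  linearly independent, so their valuations add up to at most $1$.
  Thus $v(\Delta)\leq1-2e$, and it suffices to see that $e$ is an
  integer.

  Suppose that the inertia group $I$ is non-trivial. The $I$-orbit of
  a factor of positive valuation spans a copy of the regular
  representation of $I$, on which $v$ is positive. This space contains
  a nonzero invariant vector, whose valuation is at least $1$ by
  remark~\ref{rem:inertia}, and a second, independent vector. That
  contradicts \eqref{eq:sum}.
\end{proof}

The symplectic valuations at which the $\mu_a$ have no pole can be
listed.

\begin{lem}
  \label{lem:nopole}
  Let $v$ be symplectic with $e(v)\leq0$. Then either $v=v_{f,b}$ for
  an irreducible $f\in R$ and some $b\in N_f$, or $v$ is the order
  along an irreducible element of $E[M]$.
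\end{lem}

\begin{proof}
  We first show that the inertia group $I=\langle\rho\rangle$ is
  trivial. Assume that its order $s$ is at least two. Each non-trivial
  character of $I$ occurs $r/s$ times in $N\otimes\CC$. Let
  $a_1,\ldots,a_j$ be independent eigenvectors for these characters,
  where $j=r-r/s$. Since $r\geq3$, we have $j\geq2$. As
  $v(\mu_{a_i})\geq0$, remark~\ref{rem:inertia} yields
  $$
  \sum_{i=1}^j v(\mu_{a_i})\geq\frac rs\sum_{l=1}^{s-1}\frac ls=\frac j2\geq1 .
  $$
  Choose a basis $m^{(1)},\ldots,m^{(j)}$ of $(\rho-1)M$; then
  $\det\pair{m^{(l)}}{a_i}\neq0$. By the same remark, there are roots
  of unity $c_l$ with $v(t^{m^{(l)}}-c_l)>0$. Apply \eqref{eq:pfaff}
  to the $\mu_{a_i}$ and the $t^{m^{(l)}}-c_l$. The left side is zero
  and the right side is positive, a contradiction.

  Thus $v$ is the order along a divisor $\{w=0\}$ on a smooth model of
  $L$, and the symplectic form is regular at its generic point. Up to
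  sign this form is $d\theta$, where
  $\theta=\sum_{i=1}^n\mu_{e_i}\,d\log(t_i/t_0)$. Define $b\in N$ by
  $v(t^m)=\pair{m}{b}$. Then $\theta-\mu_b\,d\log w$ is regular, and
  hence so is $d\mu_b\wedge d\log w$. It follows that $\mu_b$ takes a
  constant value $c$ on the divisor.

  If $b\neq0$, put $f=\mu_b-c$. Then $b\in N_f$, and $v(f)=1$ by
  \eqref{eq:sum}. Set $\tilde t^m=f^{-\pair{m}{b}}t^m$ in this case,
  and $\tilde t^m=t^m$ if $b=0$. The valuation $v$ is non-negative on
  $R[\tilde t^M]$, and by \eqref{eq:shear} the spectrum of this ring
  is a smooth symplectic variety. At the generic point of the center
  of $v$, extend a regular system of parameters to \'etale
  coordinates. Their Pfaffian is a unit, so \eqref{eq:pfaff} shows
  that the center is a prime divisor and that $v$ is the order along
  it. If $b\neq0$, this divisor is $\{f=0\}$, and $v=v_{f,b}$. If
  $b=0$, its equation is either an irreducible $f\in R$ or irreducible
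  in $E[M]$.
\end{proof}

\begin{notation}
  \label{not:u}
  Fix an integer $q>4r^3$, and put
  $$
  u:=(q+1)e_0+e_1,\qquad \lambda:=\lambda_{u,0}.
  $$
  We have $\pair{m}{u_i}=(q+1)m_i+m_{i+1}$, and therefore
  \begin{equation}
    \label{eq:long}
    q\,\|m\|\leq\max_i|\pair{m}{u_i}|\leq(q+2)\,\|m\| .
  \end{equation}
  Since $u$ takes the value $1$ on $(0,1,-1,0,\ldots,0)$, it is
  regular.
\end{notation}

A \emph{test family} is a family $\Sigma$ of admissible valuations $v$
of $L$, possibly with repetitions, with positive integer weights
$\nu_v$ which satisfy the product formula: for every $f\in L^*$,
almost all $v(f)$ vanish and $\sum\nu_v\,v(f)=0$. The \emph{height} of
a system $V$ is
$$
h_\Sigma(V):=-\sum_{v\in\Sigma}\nu_v\,v(V).
$$
It is additive in products and does not change if $V$ is multiplied by
an element of $L^*$.

\begin{prop}
  \label{prop:height}
  Let $\Sigma$ be a test family which contains a valuation with
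  $e(v)>0$. If $V$ is a reduced system with $\lambda(V)=0$, then
  $$
  h_\Sigma(V)\geq\frac{q}{4r^2}\,d(V).
  $$
\end{prop}

\begin{proof}
  Write $d=d(V)$. For an irreducible $f\in R$, let $k_f=\max_{b\in
    N_f}v_{f,b}(V)$. The convex hull of the exponents contains $0$, so
  this maximum exists, and it is zero for almost all $f$ up to
  scalars. Put $\Pi=\prod f^{-k_f}\in E^*$. This function is
  $\sigma$-invariant up to a constant, and
  \begin{equation}
    \label{eq:normal}
    \max_{b\in N_f}v_{f,b}(\Pi V)=0\qquad\text{for every $f$.}
  \end{equation}
  Choose $A\in V$ with a nonzero term $T=c\,t^m$, $c\in E$, such that
  $\|m\|\geq d/2$. The conjugates $\sigma^iT$ are terms of $A$ as
  well. Their exponents have sum zero, so that
  $$
  F:=\prod_{i=0}^n\Pi\,\sigma^i(T)\in E^* .
  $$

  \subsection*{Claim} We have $F=\Delta^kF'$ with $F'\in R$ and an
  integer $k\geq qd/2$.

  \subsection*{Application of the claim} The derivation
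  $\xi_i=\{\mu_{e_i},\cdot\}$ multiplies each term of $A$ by the
  $i$-th entry of its exponent, and this entry takes at most $d+1$
  values. By Lagrange interpolation, each term of $A$ is obtained by
  applying to $A$ a polynomial in $\xi_1,\ldots,\xi_n$ with constant
  coefficients and of degree at most $nd$. We estimate $v(\Pi V)$ for
  $v\in\Sigma$ in three cases.

  Assume first that $e=e(v)>0$. By \eqref{eq:pfaff}, each $\xi_i$
  lowers $v$ by at most $e+1\leq(r+1)e$. Hence $v(A)\leq
  v(\sigma^iT)+(r^2-1)de$ for all $i$. Averaging over $i$ and using
  the claim and lemma~\ref{lem:pole}, we find
  \begin{equation}
    \label{eq:polar}
    v(\Pi V)\leq\frac{v(F)}r+r^2de
    \leq\frac{v(F')}r-\Bigl(\frac q{2r}-r^2\Bigr)de
    \leq\frac{v(F')}r-\frac{qd}{4r^2}.
  \end{equation}
  The last step uses $q>4r^3$ and $e\geq1/r$.

  If $e(v)\leq0$ and $v$ is symplectic, then $v(\Pi V)\leq0$. This
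  follows from lemma~\ref{lem:nopole}, from \eqref{eq:normal} and from
  the fact that $V$ is reduced.

  If $e(v)\leq0$ and $v$ is logarithmic, then the $\xi_i$ do not lower
  $v$, so that $v(\Pi V)\leq v(F)/r$. The derivations
  $t^{-m'}\{\cdot,t^{m'}\}$, $m'\in M$, do not lower $v$ either. They
  act on $R$ as partial derivatives, and a suitable composite takes
  $F$ to a nonzero constant. Thus $v(F)\leq0$, and again $v(\Pi
  V)\leq0$.

  Since $F'$ is a polynomial, $v(F')\geq0$ whenever $e(v)\leq0$. By
  the product formula, $\sum_{e(v)>0}\nu_v\,v(F')\leq0$. Summing
  \eqref{eq:polar} now gives
  $$
  h_\Sigma(V)=h_\Sigma(\Pi V)\geq-\sum_{e(v)>0}\nu_v\,v(\Pi V)
  \geq\frac{qd}{4r^2}.
  $$

  \subsection*{Proof of the claim} Given $f$, choose $b$ which attains
  the maximum in \eqref{eq:normal}. Then $v_{f,b}(\Pi\,\sigma^iT)\geq0$
  for all $i$, so $\ord_fF\geq0$. Hence $F\in R$.

  Now take $f=\mu_u$, so that $N_f=\ZZ u$. The function $l\mapsto
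  v_{f,lu}(\Pi V)$ is concave, and $\lambda(V)=0$ means that it has
  the same value at $0$ and at $1$. The maximum in \eqref{eq:normal}
  is therefore attained both at $b=0$ and at $b=u$. Consequently the
  coefficient of $t^{\sigma^im}$ in $\Pi\,\sigma^iT$ vanishes along $f$
  to order at least $\max(0,-\pair{\sigma^im}{u})$. The numbers
  $\pair{\sigma^im}{u}$ have sum zero, so \eqref{eq:long} gives
  $$
  \ord_fF\geq\sum_i\max(0,-\pair{\sigma^im}{u})
  \geq\max_i|\pair{\sigma^im}{u}|\geq\frac{qd}2 .
  $$
  Since $F$ is $\sigma$-invariant up to a constant, it has the same
  order along each of the pairwise coprime factors of $\Delta$.
\end{proof}

\section{Walls between coordinates}

We keep notation~\ref{not:u}. The height inequality will be applied
twice: first to the orbits of the Hamiltonian flow of a coordinate,
and then to the orbits of a second torus.

\begin{prop}
  \label{prop:separate}
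  We have $\lambda(x)\neq0$ for every coordinate $x$. If $\lambda(x)$
  and $\lambda(x')$ have opposite signs, then
  $$
  q\leq q\,d(x')\leq4r^4\deg_xx' .
  $$
\end{prop}

\begin{proof}
  Write $K=K_x(y)$ and consider the places of $K$ over $K_x$. In the
  Darboux system to which $x$ and $y$ belong, the finite places are
  prime divisors of $\CC^{2n}$. At the place $y=\infty$ the bivector
  is logarithmic. Their extensions to $L$ are therefore admissible.
  Weighted by the degree of the place times the local degree of the
  extension, they form a test family $\Sigma$, and
  $$
  h_\Sigma(V_x)=0,\qquad h_\Sigma(V_{x'})=r^2\deg_xx' .
  $$
  Some $v\in\Sigma$ has $e(v)>0$. Otherwise the $\mu_a$ would be
  algebraic over $K_x$ and would commute with $x$, which
  remark~\ref{rem:E} excludes.

  Since $d(x)\geq1$, proposition~\ref{prop:height} shows that
  $\lambda(x)\neq0$. If the signs are opposite, put
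  $\alpha=|\lambda(x')|$ and $\beta=|\lambda(x)|$. Then
  $\lambda(V_x^\alpha V_{x'}^\beta)=0$, and the same proposition gives
  $\beta r^2\deg_xx'\geq q\beta\,d(x')/4r^2$.
\end{proof}

\begin{rem}
  This already shows that $\tau_u$ is wild. The sign of $\lambda$ is
  constant on the orbit of $x_1$ under the tame subgroup, whereas
  $\lambda(\tau_u^kx_1)=\lambda_{u,k}(x_1)$ takes both signs.
\end{rem}

We call $g\in G$ \emph{monomial} if it extends to an automorphism of
$L$ with $g(\mu_a)=\mu_{\gamma a}$ and $g(t^m)\in E^*\,t^{\gamma m}$,
where $\gamma\in GL(N)$ normalizes $\langle\sigma\rangle$ and acts on
$M$ contragrediently. The monomial elements form a group.

\begin{lem}
  \label{lem:monomial}
  If $g$ is monomial, then $\lambda\circ g=\lambda_{u',k}$ for some
  regular $u'$ and some $k\in\ZZ$.
\end{lem}

\begin{proof}
  The vector $u'=\gamma^{-1}u$ is regular. Since $g$ preserves $E[M]$
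  and commutes with the norm, we may take $V_{gx}=gV_x$. The valuations
  $v_{\mu_u,0}$ and $v_{\mu_u,u}$ are symplectic: by \eqref{eq:shear}
  they belong to divisors on symplectic models of $L$, and no
  non-trivial power of $\sigma$ fixes them. Their composites with $g$
  are again symplectic, satisfy $e\leq0$ and are positive on
  $\mu_{u'}$. By lemma~\ref{lem:nopole} these composites are
  $v_{\mu_{u'},ku'}$ and $v_{\mu_{u'},k'u'}$ for some $k$ and $k'$.
  Their values on $t^m$ differ by $\pair{\gamma m}{u}=\pair{m}{u'}$,
  so $k'=k+1$.
\end{proof}

\begin{prop}
  \label{prop:rigid}
  Let $g\in G$. Assume that there are coordinates $x$, $x'$ and
  positive integers $\alpha$, $\beta$ with
  $$
  \alpha\lambda(x)+\beta\lambda(x')=0=\alpha\lambda(gx)+\beta\lambda(gx').
  $$
  Then $g$ is monomial.
\end{prop}

\begin{proof}
  Put $V=V_x^\alpha V_{x'}^\beta$ and $V'=V_{gx}^\alpha
  V_{gx'}^\beta$. After replacing $(g,x,x')$ by $(g^{-1},gx,gx')$ if
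  necessary, we may assume that $d(V')\leq d(V)$. Extend $g$ to an
  algebraic closure of $L$, and let $L'$, $E'$, $\mu'_a$, $t'^m$ be the
  images of $L$, $E$, $\mu_a$, $t^m$ under $g^{-1}$. The space
  $g^{-1}V'\subset E'[t'^M]$ differs from $V$ by a factor in $K^*$.

  Write $L'=E'(w_1,\ldots,w_n)$, where $w_i=g^{-1}(t_i/t_0)$. Fix $i$,
  and consider the places of $L'$ over $L_i:=E'(w_l: l\neq i)$. They
  are unramified over $K$, because they are trivial on $E'$ and
  $\Gal(L'/K)$ acts faithfully on $E'$. At $w_i=0$ and $w_i=\infty$
  the bivector is logarithmic. The other places are divisors on the
  cotangent bundle of the torus. If we extend these places to $LL'$,
  with the usual weights, and restrict them to $L$, we thus obtain a
  test family $\Sigma$. The elements of $g^{-1}V'$ are Laurent
  polynomials in $w_i$ with exponents in an interval of length
  $d(V')$. As $[LL':L']\leq r$,
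  $$
  h_\Sigma(V)=h_\Sigma(g^{-1}V')\leq r\,d(V')<\frac q{4r^2}\,d(V).
  $$
  By proposition~\ref{prop:height}, the $\mu_a$ have no poles in
  $\Sigma$. They are therefore algebraic over $L_i$ and annihilated by
  $\partial/\partial w_i$. This holds for all $i$, so $E$ is algebraic
  over $E'$. Both fields have transcendence degree $n$, and hence they
  have the same algebraic closure $\bar E$.

  Since $L=KE$ and $L'=KE'$, we have $K\bar E=\bar E(t^M)=\bar
  E(t'^M)$. Consider the $\bar E$-linear derivations $\{f,\cdot\}$ of
  this field, $f\in\bar E$. Their span over $\bar E$ is that of the
  $\{\mu_a,\cdot\}$, and also that of the $\{\mu'_a,\cdot\}$. Their
  common eigenvectors with eigenvalues in $\bar E$ thus form the group
  $$
  \bar E^*\,t^M=\bar E^*\,t'^M .
  $$
  The group $\Gal(K\bar E/K)$ acts on the quotient of this group by
  $\bar E^*$. By the first description the kernel of the action is
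  $\Gal(K\bar E/L)$, and by the second it is $\Gal(K\bar E/L')$. Hence
  $L=L'$ and $E=L\cap\bar E=E'$. So $g$ preserves $L$ and $E$, and
  $g(t^m)\in E^*t^{\gamma m}$ for some $\gamma$ which normalizes
  $\langle\sigma\rangle$. Finally, $g(\mu_a)-\mu_{\gamma a}$ commutes
  with $E$ and with all $t^m$, so it is a constant. Its trace over $K$
  is zero, and so it vanishes.
\end{proof}

\begin{notation}
  A \emph{wall} is a function $\lambda\circ g$ on the set of
  coordinates, where $g\in G$, considered up to sign. The group $G$
  acts on the set of walls. By proposition~\ref{prop:separate}, a wall
  does not take the value zero. It \emph{separates} two coordinates if
  its values on them have opposite signs.
\end{notation}

\begin{lem}
  \label{lem:finite}
  Two coordinates $x$ and $x'$ are separated by only finitely many
  walls, and by none if $4r^4\deg_xx'<q$.
\end{lem}

\begin{proof}
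  Assume that $\lambda\circ g$ separates $x$ and $x'$. Apply
  proposition~\ref{prop:separate} to $gx$ and $gx'$, in both orders.
  This proves the second assertion and bounds $d(gx)$ and $d(gx')$
  independently of $g$. By \eqref{eq:long}, $|\lambda(V)|\leq(q+2)d(V)$
  for every reduced system. The pair
  $(\alpha,\beta)=(|\lambda(gx')|,|\lambda(gx)|)$ therefore takes only
  finitely many values.

  If $g$ and $g_0$ give the same pair, then $gg_0^{-1}$ is monomial,
  by proposition~\ref{prop:rigid} applied to $g_0x$ and $g_0x'$. By
  lemma~\ref{lem:monomial}, $\lambda\circ g=\lambda_{u',k}\circ g_0$.
  Lemma~\ref{lem:signs} shows that only finitely many of the functions
  $\lambda_{u',k}$ have opposite signs on $g_0x$ and $g_0x'$.
\end{proof}

\begin{lem}
  \label{lem:odd}
  For every coordinate $x$, the number of walls which separate $x$ and
  $\iota_ux$ is odd.
\end{lem}

\begin{proof}
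  Write $\iota=\iota_u$. Let $u'$ be regular. Put $c=1$ if $u'$ is one
  of the $u_i$, put $c=-1$ if $-u'$ is, and put $c=0$ otherwise. By
  \eqref{eq:tau}, $v_{\mu_{u'},ku'}\circ\iota=v_{\mu_{u'},(c-k)u'}$,
  and hence
  \begin{equation}
    \label{eq:reflect}
    \lambda_{u',k}\circ\iota=-\lambda_{u',c-k-1}.
  \end{equation}
  In particular $\lambda\circ\iota=-\lambda$. The involution $\iota$
  permutes the finite set of walls which separate $x$ and $\iota x$,
  and $\pm\lambda$ is a fixed point. We show that there is no other.

  Let $\lambda'=\lambda\circ g$ represent a fixed point. Since it
  separates $x$ and $\iota x$, we have $\lambda'\circ\iota=-\lambda'$.
  Proposition~\ref{prop:rigid} applies with $x'=\iota x$ and
  $\alpha=\beta=1$, so $\lambda'=\lambda_{u',k}$ by
  lemma~\ref{lem:monomial}. Now \eqref{eq:reflect} and
  lemma~\ref{lem:signs}(3) give $2k=c-1$. Thus $(u',k)$ is $(u_i,0)$
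  or $(-u_i,-1)$. As reduced systems are $\sigma$-invariant,
  $\lambda'=\pm\lambda$ in both cases.
\end{proof}

We can now prove the main result for the Poisson field.

\begin{thm}
  \label{thm:poisson}
  For every $n\geq2$ there are positive numbers $\delta_i\to\infty$ and
  a surjective homomorphism
  $$
  \chi=(\chi_1,\chi_2,\ldots):G\to\bigoplus_{i\geq1}\ZZ/2
  $$
  such that $\chi_i(g)=0$ whenever $|g|<\delta_i$. In particular, the
  tame subgroup lies in the kernel. The images of the involutions
  $\iota_u$ generate the target.
\end{thm}

\begin{proof}
  For fixed $q$, let $S(x,x')$ be the number of walls which separate
  $x$ and $x'$. It is invariant under $G$, and $S(x,x'')\equiv
  S(x,x')+S(x',x'')$ modulo $2$. Therefore
  $$
  \chi^{(q)}(g):=S(x_1,gx_1)\bmod2
  $$
  is a homomorphism. It vanishes if $|g|<q/4r^4$, by
  lemma~\ref{lem:finite}. It takes the value $1$ on the involution
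  $\iota^{(q)}:=\iota_u$ which belongs to $q$, by lemma~\ref{lem:odd}.

  Choose $4r^3<q_1<q_2<\cdots$ with $q_{i+1}>4r^4|\iota^{(q_i)}|$, and
  put $\chi_i=\chi^{(q_i)}$ and $\delta_i=q_i/4r^4$. Then $\chi$ takes
  values in the direct sum. The $i$-th entry of $\chi(\iota^{(q_i)})$
  is $1$ and all later entries are $0$, so these elements generate.
\end{proof}

\section{Reduction modulo $p$}
\label{sec:modp}

It remains to carry the result over to $D_n$. Let $A_n$ denote the
Weyl algebra, with $[\partial_i,x_j]=\delta_{ij}$. The \emph{degree}
of $f\in D_n$ is the least $\delta$ such that $f=ab^{-1}$ with $a,b\in
A_n(\CC)$ of total degree at most $\delta$.

We use the following fact from \cite{Rev73}. If $k$ is a field of
characteristic $p$, then $A_n(k)$ is an Azumaya algebra of rank
$p^{2n}$ over its center, which is the polynomial ring in the $x_i^p$
and $\partial_i^p$.

\begin{prop}
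  \label{prop:flat}
  One can assign to every endomorphism $g$ of $D_n$ a Poisson
  endomorphism $g^\flat$ of $K$, with $(gg')^\flat=g^\flat g'^\flat$,
  so that the following holds.
  \begin{enumerate}
  \item If $g$ is inner, then $g^\flat$ is the identity.
  \item If $g(x_1)$ commutes with $x_1$, then
    $\{x_1,g^\flat(x_1)\}=0$.
  \item The numerator and the denominator of $g^\flat(x_1)$ have
    degree at most $\deg g(x_1)$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Fix a non-principal ultrafilter on the set of primes. All products
  below are ultraproducts, and all statements about $p$ are meant for
  almost all $p$. Let $k_p=\overline{\mathbb F}_p$, and let $W_p$ be
  its ring of Witt vectors. The field $\prod k_p$ is algebraically
  closed, of characteristic zero and of the cardinality of the
  continuum. We identify it with $\CC$. It is the residue field of the
  henselian local ring $\prod W_p$. This ring contains $\QQ$, and so
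  the residue map has a section $\CC\to\prod W_p$, which we fix.

  Since $A_n(k_p)$ is a domain, the $p$-adic order on $A_n(W_p)$
  extends to a valuation of its skew field of fractions. Let $O_p$ be
  the valuation ring. Then $\bar D_p=O_p/p$ is the skew field of
  fractions of $A_n(k_p)$, with center $Z_p=k_p(x_i^p,\partial_i^p)$.
  The map $A_n(\CC)\to\prod O_p$ sends nonzero elements to units, so
  it extends to $D_n$. We write $(f_p)$ for the image of $f\in D_n$,
  and $\bar f_p\in\bar D_p$ for the residue of $f_p$.

  For $a,b\in Z_p$ with lifts $\tilde a,\tilde b\in O_p$, let
  $\{a,b\}$ be the residue of $-[\tilde a,\tilde b]/p$. This is
  independent of the lifts and is a $k_p$-linear derivation in each
  argument. In $A_n(\ZZ)$ we have
  \begin{equation}
    \label{eq:wilson}
    [\partial_i^p,x_i^p]=\sum_{l=1}^p\binom pl^2l!\,x_i^{p-l}\partial_i^{p-l}
    \equiv-p\pmod{p^2}.
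  \end{equation}
  So this bracket is the standard one in the variables $x_i^p$ and
  $\partial_i^p$. By $x_i\mapsto(x_i^p)$, $y_i\mapsto(\partial_i^p)$
  we identify the Poisson field $K$ with the subfield of $\prod Z_p$
  which consists of the sequences of rational functions of bounded
  degree.

  Now let $g$ be an endomorphism, and let $f$ run through the images
  of the $2n$ generators. The $f_p$ satisfy the Weyl relations.
  Together with $Z_p$, the $\bar f_p$ generate a division subalgebra
  of $\bar D_p$. Its center $Z'$ contains the $\bar f_p^{\,p}$, and by
  the Azumaya property its dimension over $Z'$ is $p^{2n}$. Hence
  $Z'=Z_p$ and $\bar f_p^{\,p}\in Z_p$. By \eqref{eq:wilson} these
  $p$-th powers satisfy the Darboux relations. Their Jacobian is thus
  nonzero, and they are algebraically independent. Every nonzero ideal
  of $A_n(k_p)$ meets the center, so the $\bar f_p$ define an
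  injection $A_n(k_p)\to\bar D_p$. It extends to an endomorphism $g_p$
  of $\bar D_p$ which restricts to a Poisson endomorphism of $Z_p$. By
  construction $g_p(\bar h_p)=\overline{g(h)}_p$ for every $h\in D_n$,
  whence $(gg')_p=g_pg'_p$.

  Next we bound degrees. Let $\nu:\bar D_p\to Z_p$ be the determinant
  of left multiplication, and let $f=ab^{-1}$ with $a$, $b$ of degree
  at most $\delta$. Computing in the basis of monomials with exponents
  less than $p$, we see that $\nu(\bar a_p)$ and $\nu(\bar b_p)$ are
  polynomials of degree at most $\delta p^{2n-1}$ in the variables
  $x_i^p$, $\partial_i^p$. Since $\bar f_p^{\,p}$ is central,
  $$
  \bigl(\bar f_p^{\,p}\bigr)^{p^{2n}}=\nu\bigl(\bar f_p^{\,p}\bigr)
  =\nu(\bar a_p)^p/\nu(\bar b_p)^p .
  $$
  The numerator and the denominator of $\bar f_p^{\,p}$ therefore have
  degree at most $\delta$. It follows that $(g_p)$ preserves
  $K\subset\prod Z_p$. We let $g^\flat$ be its restriction, and (3) is
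  proved. If $g$ is inner, then so is $g_p$, which gives (1). For (2),
  note that the lifts $x_1^p$ and $g(x_1)_p^p$ commute in $O_p$.
\end{proof}

\begin{thm}
  \label{thm:skew}
  For every $n\geq2$, the homomorphism
  $$
  \Aut(D_n)\to\bigoplus_{i\geq1}\ZZ/2,\qquad g\mapsto\chi(g^\flat)
  $$
  is surjective. It vanishes on the tame subgroup, and its $i$-th
  component vanishes on every $g$ with $\deg g(x_1)<\delta_i$.
\end{thm}

\begin{proof}
  The vanishing statements follow from proposition~\ref{prop:flat} and
  theorem~\ref{thm:poisson}. For surjectivity, it suffices to show
  that each $\iota_u$ is conjugate in $G$ to some $g^\flat$.

  Put $t_i/t_0=x_i$ and $\hat\mu_{e_i}=x_i\partial_i$ for $1\leq i\leq
  n$, and extend $\hat\mu$ linearly to $N$. Then
  $[\hat\mu_a,t^m]=\pair{m}{a}t^m$, and $\sigma$ acts on $D_n$ as a
  change of variables. In the same way, $t_i/t_0=x_i$ and
  $\mu_{e_i}=x_iy_i$ identify $L$ with a copy of $K$. Inside $\prod
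  Z_p$, the element $t^m$ of $L$ is then the sequence $(t^{pm})$.
  Since $(x_i\partial_i)^p-x_i\partial_i=x_i^p\partial_i^p$ in
  characteristic $p$, the element $\mu_a$, $a\in N$, is the sequence
  $(\hat\mu_a^p-\hat\mu_a)$. Hence $\sigma^\flat=\sigma$, and the
  inversion $(\hat\mu_a,t^m)\mapsto(-\hat\mu_a,t^{-m})$ of $D_n$ is
  sent to the inversion of $L$.

  For $l\in\ZZ$, let $(z)_l=\Gamma(z+l)/\Gamma(z)\in\QQ(z)$. The
  identity $(z+l')_l\,(z)_{l'}=(z)_{l+l'}$ shows that
  $$
  \hat\tau(\hat\mu_a)=\hat\mu_a,\qquad
  \hat\tau(t^m)=t^m\prod_{i=0}^n(\hat\mu_{u_i})_{\pair{m}{u_i}}
  $$
  defines an automorphism of $D_n$, which commutes with $\sigma$. As
  $(z)_{pl}=(z^p-z)^l$ in characteristic $p$, we have
  $\hat\tau^\flat=\tau_u$. Composing with the inversion, we obtain an
  automorphism $\hat\iota$ which commutes with $\sigma$ and satisfies
  $\hat\iota^\flat=\iota_u$ on $L$.

  With $f_i$ and $z_1$ as in section~\ref{sec:cover}, let
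  $\varepsilon$ be the endomorphism $x_i\mapsto f_i$,
  $\partial_i\mapsto\partial/\partial f_i$ of $D_n$. Its image is
  $D_n^\sigma$. This is a special case of \cite{FS20}, and can be seen
  as follows. The space $\bigoplus_{l=0}^{n}z_1^l\,\varepsilon(D_n)$
  has finite right dimension over $\varepsilon(D_n)$ and is stable
  under left multiplication by $A_n(\CC)$. It is therefore stable
  under the inverses of the nonzero elements of $A_n(\CC)$, and so it
  equals $D_n$. Its invariant part is the summand with $l=0$.

  Since $\sigma\varepsilon=\varepsilon$, the image of
  $\varepsilon^\flat:K\to L$ lies in $L^\sigma$. The functions
  $f_i':=\varepsilon^\flat(x_i)$ arise from the $f_i$ by applying the
  Frobenius automorphism of $\prod k_p$ to the coefficients, so they
  also generate $\CC(t^M)^\sigma$. If $\eta_i'$ is the symbol of
  $\partial/\partial f_i'$, then $L^\sigma=\CC(f_i',\eta_i')$. Each
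  $\varepsilon^\flat(y_i)-\eta_i'$ commutes with all $f_l'$ and hence
  lies in $\CC(f_1',\ldots,f_n')$. Thus $\varepsilon^\flat:K\to
  L^\sigma$ is a Poisson isomorphism.

  Finally, put $g=\varepsilon^{-1}\hat\iota\,\varepsilon\in\Aut(D_n)$.
  Then $\varepsilon^\flat g^\flat=\iota_u\,\varepsilon^\flat$, so
  $g^\flat$ is conjugate to $\iota_u$ in $G$.
\end{proof}

The automorphism $g$ just constructed satisfies $\chi^{(q)}(g^\flat)=1$
for $u=(q+1)e_0+e_1$ and $q>4(n+1)^3$, and is thus wild. For $D_2$ one
may take $q=109$.

\begin{cor}
  Let $n\geq2$ and $\delta>0$. The tame automorphisms of $D_n$,
  together with all automorphisms $g$ such that $\deg
  g(x_1)\leq\delta$, lie in a normal subgroup of infinite index in
  $\Aut(D_n)$. The same holds in the group of birational
  symplectomorphisms of $\CC^{2n}$ for the elements with
  $|g|\leq\delta$. Neither this group nor the group of outer
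  automorphisms of $D_n$ is perfect or simple.
\end{cor}

\begin{proof}
  By theorems~\ref{thm:poisson} and \ref{thm:skew}, the automorphisms
  in question map into the finite subgroup
  $\bigoplus_{\delta_i\leq\delta}\ZZ/2$ of an infinite elementary
  abelian quotient, and the inner automorphisms map to zero.
\end{proof}

\begin{thebibliography}{HTWZ25}

\bibitem[BK05]{BK05}
A.~Belov-Kanel and M.~Kontsevich, \emph{Automorphisms of the Weyl
algebra}, Lett. Math. Phys. \textbf{74} (2005), 181--199.

\bibitem[Bla13]{Bla13}
J.~Blanc, \emph{Symplectic birational transformations of the plane},
Osaka J. Math. \textbf{50} (2013), 573--590.

\bibitem[BLZ21]{BLZ21}
J.~Blanc, S.~Lamy and S.~Zimmermann, \emph{Quotients of
higher-dimensional Cremona groups}, Acta Math. \textbf{226} (2021),
211--318.

\bibitem[Dix68]{Dix68}
J.~Dixmier, \emph{Sur les alg\`ebres de Weyl}, Bull. Soc. Math. France
\textbf{96} (1968), 209--242.

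\bibitem[FS20]{FS20}
V.~Futorny and J.~Schwarz, \emph{Noncommutative Noether's problem vs
classic Noether's problem}, Math. Z. \textbf{295} (2020), 1323--1335.

\bibitem[GZ26]{GZ26}
K.~Goodearl and J.~J. Zhang, \emph{Poisson fields of two variables},
arXiv:2605.24835.

\bibitem[HP98]{HP98}
F.~Haglund and F.~Paulin, \emph{Simplicit\'e de groupes
d'automorphismes d'espaces \`a courbure n\'egative}, Geom. Topol.
Monogr. \textbf{1} (1998), 181--248.

\bibitem[HTWZ25]{HTWZ}
H.~Huang, X.~Tang, X.~Wang and J.~J. Zhang, \emph{Poisson valuations},
J. Algebra (2025).

\bibitem[LS24]{LS24}
H.-Y. Lin and E.~Shinder, \emph{Motivic invariants of birational
maps}, Ann. of Math. (2) \textbf{199} (2024), 445--478.

\bibitem[LZ24]{LZ24}
K.~Loginov and Z.~Zhang, \emph{Birational invariants of volume
preserving maps}, arXiv:2410.05036.

\bibitem[Pre10]{Pre10}
A.~Premet, \emph{Modular Lie algebras and the Gelfand--Kirillov
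conjecture}, Invent. Math. \textbf{181} (2010), 395--420.

\bibitem[Rev73]{Rev73}
P.~Revoy, \emph{Alg\`ebres de Weyl en caract\'eristique $p$}, C. R.
Acad. Sci. Paris S\'er. A \textbf{276} (1973), 225--228.

\bibitem[Sch20]{Sch20}
J.~Schwarz, \emph{A Poisson analogue of Noether's problem},
arXiv:2002.02382.

\bibitem[Tel21]{Tel21}
C.~Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory},
J. Eur. Math. Soc. \textbf{23} (2021), 3497--3520.

\bibitem[Tsu05]{Tsu05}
Y.~Tsuchimoto, \emph{Endomorphisms of Weyl algebra and
$p$-curvatures}, Osaka J. Math. \textbf{42} (2005), 435--452.

\end{thebibliography}

\end{document}
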